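\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{claim}{Claim}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\lk}{\mathrm{lk}}

\begin{document}

\title[Growth of the number of knot types]{The growth of the number of knot types of periodic Reeb orbits in dimension three and self-intersections of closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a Reeb flow on a closed connected three-manifold has periodic orbits of infinitely many knot types, unless all of its orbits are periodic or exactly two of them are. More precisely, the number of knot types represented by orbits of period $\le L$ is eventually at least $cL^2$ with $c>0$. The exponent is optimal, and no genericity is assumed. As an application, we show that a Riemannian two-sphere whose closed geodesics have a bounded number of self-intersections is Zoll, and that a projective plane with this property has constant curvature.
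\end{abstract}

\maketitle

\section{Introduction}

A periodic orbit of a three-dimensional flow is a knot. Birman and Williams \cite{BW1,BW2} began the systematic study of the knots that occur in a given flow; see \cite{GHS} for an account. A basic problem of the subject is to decide which flows carry infinitely many different knots. Having infinitely many periodic orbits is not enough, as the Hopf flow shows. The classical sufficient condition is the following one \cite{FW}.

\begin{theorem*}[Franks--Williams]
A smooth flow on $\mathbb{S}^3$ with positive topological entropy has periodic orbits of infinitely many knot types.
\end{theorem*}

For Reeb flows, much is known about the number of periodic orbits. On a closed connected three-manifold there are at least two \cite{CGH}. There are either two or infinitely many: this was proved for convex energy surfaces in \cite{HWZ}, for nondegenerate forms in \cite{CDR}, for torsion first Chern class in \cite{CGHHL}, and very recently in general in \cite{BS}. When there are infinitely many, Hryniewicz conjectured that their number grows at least quadratically with the period (see \cite{Albach}). Quadratic growth was obtained for area preserving annulus homeomorphisms by Neumann \cite{Neumann} and by Liu, Wang and Yan \cite{LWY}, and for reversible Finsler two-spheres by Albach \cite{Albach}.

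These results do not say whether the orbits are different as knots. Orbits with prescribed topology are known to exist under non-resonance conditions, by the work of Angenent \cite{Angenent} on satellites of simple closed geodesics and of Hryniewicz, Momin and Salom\~ao \cite{HMS} on complements of Hopf links. In this article we determine all the three-dimensional Reeb flows that carry only finitely many knot types, and we give the optimal lower bound for the growth of the number of knot types in the other cases.

\subsection{The growth of the number of knot types for Reeb flows}

Let $Y$ be a closed connected oriented three-manifold with a nonsingular flow. All flows and contact forms are $C^\infty$. We regard a periodic orbit as an embedded circle, and \emph{period} means minimal period. A \emph{knot type} is an isotopy class of embedded circles in $Y$. Let
\[\cK(L)=\sharp\{\text{knot types of periodic orbits with period}\le L\}.\]
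A Reeb flow is called \emph{Besse} if all of its orbits are periodic.

\begin{theorem}\label{thm: main}
For the Reeb flow of a contact form on a closed connected three-manifold, exactly one of the following holds:
\begin{itemize}
\item[i)] the flow is Besse;
\item[ii)] the flow has exactly two periodic orbits;
\item[iii)] $\displaystyle\liminf_{L\to+\infty}\cK(L)/L^2>0$.
\end{itemize}
\end{theorem}

The orbits of a Besse flow are the fibres of a Seifert fibration \cite{Epstein}, so they have finitely many knot types. Thus i) and ii) are exactly the cases with finitely many knot types. As far as we know, this qualitative statement is new even for convex energy surfaces in $\R^4$. Since different knot types require different orbits, Theorem~\ref{thm: main} also contains the bound conjectured by Hryniewicz.

For flows with positive entropy we prove a stronger estimate, which does not use the contact form. It extends the theorem of Franks and Williams, for nonsingular flows, to all closed oriented three-manifolds.

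\begin{theorem}\label{thm: positive}
If a nonsingular flow on a closed connected oriented three-manifold has positive topological entropy, then $\cK(L)/L^r\to+\infty$ as $L\to+\infty$, for every $r$.
\end{theorem}

\begin{remark}
The exponent in Theorem~\ref{thm: main} cannot be improved. The Reeb flow on $\{|z_1|^4+|z_2|^4=1\}\subset\mathbb{C}^2$ satisfies neither i) nor ii). Apart from the two coordinate circles, its periodic orbits are $(p,q)$ torus knots with $|p|+|q|$ bounded by a constant times the period. Hence $\cK(L)=O(L^2)$. Also, the contact form cannot be replaced by an invariant volume, because every closed three-manifold carries a nonsingular volume preserving flow with finitely many periodic orbits \cite{Kuperberg}.
\end{remark}

\subsection{Self-intersections of closed geodesics}

The \emph{self-intersection number} of a prime closed geodesic $\gamma$ on a surface is the number of pairs $\{s,t\}$ of distinct parameters with $\gamma(s)=\gamma(t)$. Its \emph{flat knot type} is its class under deformations through immersed curves without self-tangencies. A metric on $\mathbb{S}^2$ is \emph{Zoll} if all of its geodesics are simple, closed and of the same length.

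\begin{theorem}\label{thm: geodesics}
Let $g$ be a Riemannian metric on $\mathbb{S}^2$ that is not Zoll, or a Riemannian metric on $\R P^2$ whose curvature is not constant. Then $g$ has prime closed geodesics with arbitrarily large self-intersection numbers. Moreover, there is $c>0$ such that, for all large $L$, the prime closed geodesics of length $\le L$ have at least $cL^2$ different flat knot types.
\end{theorem}

In particular, a two-sphere on which every prime closed geodesic is simple is Zoll.

\subsection{Organization of the paper}
Section 2 collects the results that we quote. One of them, the existence of Birkhoff sections, comes from the recent preprint \cite{BS}. Theorems \ref{thm: main} and \ref{thm: positive} are proved in Section 3. In Section 4 we discuss closed geodesics and deduce Theorem~\ref{thm: geodesics}.

\section{Preliminaries}

\subsection{Slopes on a torus}\label{sec: slopes}

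Let $T$ be a torus, and fix a norm on $H_1(T;\R)$. A primitive class $h\in H_1(T;\Z)$ is represented by a simple closed curve $k(h)\subset T$, which is unique up to isotopy. By a \emph{sector} we mean a closed convex cone in $H_1(T;\R)$ that has nonempty interior and contains no line.

An interval of length $\delta$ contains asymptotically $3\delta n^2/\pi^2$ irreducible fractions with denominator $\le n$ (see \cite{Neumann} and \cite[Section 2.1]{LWY}). So, for every sector there is $c>0$ such that, for large $R$, the sector contains at least $cR^2$ primitive classes of norm $\le R$.

\subsection{Birkhoff sections}

Let $\lambda$ be a contact form on $Y$, and $B$ a finite union of periodic Reeb orbits. Replacing each point of $B$ by its circle of normal directions, we get a compact manifold $Y_B$ to which the flow extends smoothly. The following theorem states that a $\partial$-strong Birkhoff section always exists.

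\begin{theorem}[{\cite[Theorem 1 and the subsequent remark]{BS}}]\label{thm: section}
For a suitable $B$, there is a compact surface $S\subset Y_B$, with $\partial S=S\cap\partial Y_B$, that is transverse to the extended flow and meets each of its orbits in forward and backward time.
\end{theorem}

Each component of $S$ has the same properties, so we take $S$ connected. Let $f:S\to S$ be the return map and $\tau$ the return time, which is bounded. The form $d\lambda$ is an area form of finite total area on the interior of $S$, and
\begin{equation}\label{eq: exact}
f^*\lambda-\lambda=d\tau .
\end{equation}

We call a finite union $\cL$ of periodic orbits \emph{admissible} if it contains $B$ and has at least three components. Then $S_\cL=\mathrm{int}(S)\setminus\cL$ is a closed surface with at least three punctures, so its Euler characteristic is negative. The manifold $Y\setminus\cL$ is the mapping torus of $f|_{S_\cL}$.

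\subsection{Surface homeomorphisms}\label{sec: surfaces}

We use the Nielsen--Thurston classification \cite{Boyland,FM}. If the class of $f|_{S_\cL}$ has a pseudo-Anosov component, then $f$ has positive topological entropy, and so does the flow. Hence, for a flow with zero entropy, $f|_{S_\cL}$ is isotopic to a homeomorphism in \emph{standard form}. This means that it preserves a possibly empty union of disjoint essential annuli, that the complementary pieces have negative Euler characteristic, and that it has finite order on these pieces. If the class of $f|_{S_\cL}$ has finite order, no annuli are needed. Otherwise a power of the class is a product of Dehn twists in the annuli, and at least one exponent is nonzero.

We also need two results on periodic points.

\begin{theorem}[\cite{FH,LC05,LC06}]\label{thm: hamiltonian}
Let $g\neq\mathrm{Id}$ be a homeomorphism of a closed connected oriented surface that is isotopic to the identity and preserves a finite measure with full support and without atoms. In genus zero, assume that $g$ has at least three fixed points. In positive genus, assume that the rotation vector of the measure vanishes for an isotopy from the identity to $g$. Then $g$ has a periodic point that is not fixed.
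\end{theorem}

The genus zero case also follows from the last assertion of \cite[Theorem 1]{LWY}, applied to the complement of two fixed points. The second result is the topological form of the Poincar\'e--Birkhoff theorem.

\begin{theorem}[\cite{Carter,Guillou}]\label{thm: PB}
Let $u$ be a homeomorphism of the closed annulus that is isotopic to the identity, and suppose that every essential simple closed curve meets its image. If a lift of $u$ moves the two boundary lines in opposite directions, then this lift has a fixed point.
\end{theorem}

\subsection{Tori and annuli in three-manifolds}

Besides the uniqueness of the prime and JSJ decompositions, we use the following facts \cite{JS,Johannson,Waldhausen}. Here $Z$ is a compact, connected, orientable and irreducible three-manifold.

\begin{itemize}
\item[(T1)] Suppose that $\partial Z$ consists of incompressible tori, and that $Z$ is not an interval bundle over the torus or the Klein bottle. Then one can choose a slope on each boundary torus with the following property. If a $\pi_1$-injective map of an annulus into $Z$ has its boundary in $\partial Z$ and is not homotopic into $\partial Z$ relative to its boundary, then its boundary loops are multiples of the chosen slopes.
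\item[(T2)] If $T$ and $T'$ are embedded incompressible tori in $Z$ and $\pi_1(T')$ is conjugate into $\pi_1(T)$, then $T'$ is isotopic to $T$.
\item[(T3)] If $\partial Z\ne\emptyset$, then $Z$ has at most one Seifert fibration up to isotopy, unless it is a solid torus, a product $T^2\times[0,1]$, or the twisted interval bundle over the Klein bottle. The last manifold has two.
\end{itemize}

\subsection{Templates}\label{sec: templates}

A nonsingular flow on $Y$ with positive entropy has a horseshoe \cite{Katok,LS}. So it has a hyperbolic periodic orbit with positive multipliers and with a transverse homoclinic orbit. We call such a periodic orbit \emph{good}.

Let $\gamma$ be good. By the construction of Birman and Williams \cite{BW2,GHS}, a homoclinic orbit of $\gamma$ gives an embedded branched surface, called a \emph{template}, with one branch segment and two strips $a$ and $b$. The strips leave from disjoint parts of the branch segment, and each of them returns onto the whole segment. The strip $a$ closes up to an annulus with inner boundary $\gamma$, on which the orbits spiral away from $\gamma$. The strip $b$ follows the homoclinic orbit and lands on one side of this annulus. The strips may be knotted and twisted in any way.

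Every primitive cyclic word in $a$ and $b$ is the itinerary of a simple closed curve on the template. This curve is isotopic to a periodic orbit whose period is at most a constant times the length of the word. The isotopy carries the framing given by the template to the one given by the unstable manifold. The orbit is good if $b$ occurs an even number of times.

\subsection{Signatures}

For a knot $J\subset\mathbb{S}^3$ and $0<\theta<1$, let $\sigma_\theta(J)$ be the Levine--Tristram signature at $e^{2\pi i\theta}$. The lattice point formula for the signatures of torus knots \cite{Litherland} gives, for fixed $j\ge2$ and uniformly in $k\in\Z$,
\begin{equation}\label{eq: torus signature}
\sigma_\theta\big(T(j,jk+1)\big)=-k\,g_j(\theta)+O(1),\qquad
g_j(\theta)=j\sum_{i=1}^{j-1}\Big(1-2\Big|\theta-\frac ij\Big|\Big).
\end{equation}

\begin{lemma}\label{lem: independent}
Let $r\ge2$. For every large prime $d$, the functions $\theta(1-\theta)$, $g_2(\theta),\dots,g_r(\theta)$ are linearly independent on $\{\frac1d,\dots,\frac{d-1}{d}\}$.
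\end{lemma}

\begin{proof}
The $g_j$ are piecewise linear and $\theta(1-\theta)$ is not. Moreover, $g_j$ has a corner at $1/j$, while $g_i$ is smooth there for $i<j$. So the functions are independent on $(0,1)$, and their matrix of values at some $r$ points is invertible. This remains true at nearby points with denominator $d$.
\end{proof}

The next lemma is a standard variant of Rokhlin's inequality \cite{Rokhlin}.

\begin{lemma}\label{lem: rokhlin}
Let $X$ be a closed oriented smooth four-manifold and $d$ an odd prime. Let $\Sigma\subset X$ be a closed connected oriented surface, smoothly embedded except at $s$ points, where it is the cone over knots $J_1,\dots,J_s$. If $[\Sigma]=0$ in $H_2(X;\Z/d)$, then
\[\Big|2\theta(1-\theta)\,\Sigma\cdot\Sigma+\sum_{i=1}^s\sigma_\theta(J_i)\Big|\le C\qquad\text{for }\theta\in\Big\{\frac1d,\dots,\frac{d-1}d\Big\},\]
where $C$ depends only on $X$, $d$, $s$ and the genus of $\Sigma$.
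\end{lemma}

\begin{proof}
In a small ball around each singular point, replace the cone by a Seifert surface pushed into the ball. By the homological assumption, there is a $d$-fold cyclic cover of $X$ branched along the resulting smooth surface. The signature of its $e^{2\pi i\theta}$-eigenspace is $\sigma(X)-2\theta(1-\theta)\Sigma\cdot\Sigma$, by \cite{Rokhlin} or \cite[Lemma 2.1]{CG}. The part lying over the $i$-th ball contributes $\sigma_\theta(J_i)$ \cite{Viro}.

Let $(X_0,\Sigma_0)$ be the pair $(X,\Sigma)$ with the balls removed. By Smith theory, the total mod $d$ Betti number of the part lying over $X_0$ is at most
\[d\,\dim H_*(X_0,\Sigma_0;\Z/d)+\dim H_*(\Sigma_0;\Z/d).\]
This is bounded in terms of the stated data, and it bounds the signature of that part. The lemma follows from Novikov additivity.
\end{proof}

The sign convention for $\sigma_\theta$ will play no role.

\section{Proof of the main theorem}

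We prove Theorem~\ref{thm: positive} and the following description of the zero entropy case. Theorem~\ref{thm: main} will follow from the two.

\begin{theorem}\label{thm: zero}
Suppose that a Reeb flow on $Y$ has zero topological entropy, has at least three periodic orbits, and is not Besse. Then there are an embedded torus $T\subset Y$, a sector $\cS\subset H_1(T;\R)$, an automorphism $\iota$ of $H_1(T;\Z)$ and $C>0$ with the following property. For every primitive $h\in\cS$, some periodic orbit of period $\le C|h|$ is isotopic to $k(h)$ or to $k(\iota h)$.
\end{theorem}

Let us outline the arguments. In the zero entropy case, we first find a link $\cL$ for which a power of the monodromy contains a nontrivial Dehn twist. The Poincar\'e--Birkhoff theorem then gives orbits that are homotopic, in $Y\setminus\cL$, to the curves of an interval of slopes on a torus. Adding such an orbit to the link and using zero entropy again, we improve the homotopy to an isotopy. Annular covers of Dehn twists were used to find periodic orbits by Le Calvez \cite{LC22}. The relation between zero entropy and cabling is classical (see \cite{LM,Boyland}), and structural results for zero entropy Reeb flows appear in \cite{CDR,BS}.

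In the positive entropy case, we consider orbits that make $r$ long visits to a hyperbolic orbit. An isotopy between two of them produces a surface of bounded genus in a fixed four-manifold. Lemma~\ref{lem: rokhlin} then forces the durations of their visits to be almost equal. Signatures of long orbits in $\mathbb{S}^3$ were studied by Gambaudo and Ghys \cite{GG}.

We start with the lemmas.

\begin{lemma}\label{lem: infinite order}
Under the assumptions of Theorem~\ref{thm: zero}, there is an admissible link $\cL$ such that the class of $f|_{S_\cL}$ has infinite order.
\end{lemma}

\begin{proof}
Suppose that all these classes have finite order. Fix an admissible $\cL$, and $n\ge1$ such that $g=f^n$ is isotopic to the identity on $S_\cL$.

Let $K$ be a periodic orbit outside $\cL$. On $S_{\cL\cup K}$, the map $f$ is isotopic to a homeomorphism $\psi$ of finite order. Filling in the points of $K\cap S$, we regard $\psi$ as a homeomorphism of $S_\cL$ that agrees with $f$ on $K\cap S$. Then $\psi^n$ has finite order and is isotopic to the identity on $S_\cL$. Since $\chi(S_\cL)<0$, we get $\psi^n=\mathrm{Id}$. So every periodic point of $g$ is fixed.

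Extend $g$ and its isotopy to the closed surface obtained by filling in the punctures of $S_\cL$. The extension preserves the measure defined by $d\lambda$ and has at least three fixed points. The intersection number of its rotation vector with a loop $\alpha\subset S_\cL$ is, up to sign, the area swept by $\alpha$ during the isotopy. By Stokes' theorem and \eqref{eq: exact}, this area equals
\[\int_{g(\alpha)}\lambda-\int_\alpha\lambda=0.\]
So the rotation vector vanishes, and Theorem~\ref{thm: hamiltonian} gives $g=\mathrm{Id}$. Then the flow is Besse, a contradiction.
\end{proof}

\begin{lemma}\label{lem: slopes}
Let $T\subset Y$ be an embedded torus. There are finitely many lines through the origin of $H_1(T;\R)$ with the following property. If a sector meets these lines only at the origin, then the number of its primitive classes $h$ for which $k(h)$ has a given knot type is bounded independently of the knot type.
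\end{lemma}

\begin{proof}
We distinguish two cases.

\smallskip
\noindent i) \emph{$T$ is incompressible.} We show that free homotopy classes already suffice. Cutting $Y$ along spheres disjoint from $T$ and capping with balls replaces $\pi_1(Y)$ by a free factor containing $\pi_1(T)$. This does not change conjugacy between elements of $\pi_1(T)$, so we may assume that $Y$ is irreducible.

Let $Z$ be $Y$ cut along $T$. A free homotopy between essential loops on $T$ can be deformed into a finite chain of maps of annuli into $Z$ with boundary in $\partial Z$. We discard those that are homotopic into $\partial Z$ relative to the boundary, because they do not change the class in $H_1(T)$.

A remaining annulus in an interval bundle component of $Z$ changes the class by a fixed automorphism or its inverse. This is the monodromy if $Z=T^2\times[0,1]$, and an involution for a twisted interval bundle. These automorphisms generate a group $\Gamma\subset GL_2(\Z)$ that is cyclic or generated by two involutions. If some component of $Z$ is not an interval bundle, then $\Gamma$ has order at most two, and by (T1) the annuli in such components involve only finitely many slopes. Therefore, outside finitely many lines, freely homotopic classes belong to the same $\Gamma$-orbit.

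If $\Gamma$ is finite, we are done. Otherwise it has a subgroup of finite index generated by a hyperbolic or parabolic matrix, and we also exclude the eigenlines of this matrix. The group $\pm\Gamma$ acts properly on the set of the remaining rays. So only finitely many of its elements carry a ray of the sector into the sector. This gives the bound, the sign accounting for the orientations of the knots.

\smallskip
\noindent ii) \emph{$T$ is compressible.} Let $\mu$ be the slope of a compressing disc. On the side of the disc, a regular neighbourhood of the union of $T$ and the disc is a solid torus $V$ with a ball removed. Cut $Y$ along the boundary of this ball and along suitable further spheres disjoint from $V$, and cap with balls. We obtain a manifold $V\cup_TU$ with $U$ irreducible. The exterior of $k(h)$ in $Y$ is the connected sum of a fixed closed manifold with the exterior $E_h$ of $k(h)$ in $V\cup_TU$.

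Write $h=w\ell+v\mu$, where $\ell$ is a longitude of $V$, and exclude the line of $\mu$. In the sector we then have $|v|\le C|w|$, and $|w|\ge3$ with finitely many exceptions. Pushing $k(h)$ into $V$, we get $E_h=V_h\cup_TU$, where $V_h$ is a cable space. It is Seifert fibred over an annulus, its regular fibre on $T$ is $h$, and its only singular fibre is the core of $V$. The Seifert invariants of this fibre determine $|w|$, and $\pm v$ modulo $w$.

If $U$ is a solid torus, we also exclude the line of its meridian. Then, with finitely many exceptions, $E_h$ is Seifert fibred over a disc with two singular fibres of orders $\ge3$. The fibration is unique by (T3).

If $U$ is not a solid torus, then $T$ is incompressible in $U$. We exclude the fibre slopes of the JSJ piece of $U$ adjacent to $T$; there are at most two by (T3). Then $V_h$ is the JSJ piece of $E_h$ that contains $\partial E_h$, and its fibration is unique.

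In both situations $E_h$ is irreducible. It is the only prime summand with boundary of the exterior of $k(h)$ in $Y$, so it is determined by the knot type. Hence the knot type determines $|w|$ and $\pm v$ modulo $w$, up to two choices. Since $|v|\le C|w|$, it leaves a bounded number of choices for $h$.
\end{proof}

For a good orbit $\gamma$ that vanishes in $H_1(Y;\Q)$, let $\nu(\gamma)\in\Q$ be the linking number of $\gamma$ with its push-off along the unstable manifold.

\begin{lemma}\label{lem: choice}
A nonsingular flow on $Y$ with positive entropy has a good orbit $\gamma$ satisfying one of the following conditions:
\begin{itemize}
\item[(a)] $[\gamma]\ne0$ in $H_1(Y;\Q)$;
\item[(b)] all loops on the template of $\gamma$ vanish in $H_1(Y;\Q)$, and $\nu(\gamma)\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that every good orbit vanishes in $H_1(Y;\Q)$. On the template of any good orbit, the words $a$ and $ab^2$ give good orbits, so all loops on the template vanish. It remains to find a good orbit with $\nu\neq0$.

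Fix a template and consider the curve with itinerary $a^lba^{l'}b$, where $l>l'\ge1$. As its strands arrive at the branch segment, the two $b$-strands cross some of the $a$-strands, always with the same sign. The $b$-strand landing nearer to the inner boundary crosses $l+l'$ of them. The other crosses $2l'+\varepsilon$, where $\varepsilon\in\{0,1\}$ depends only on whether the strip $b$ preserves the orientation of the branch segment.

The curves $a^5bab$ and $a^4ba^2b$ have the same number of strands on each strip. So they can be made to agree, together with their ribbons in the template, outside a ball around the branch segment. Inside the ball their writhes differ by $2$. Hence their values of $\nu$ differ by $2$, and one of these two good orbits satisfies (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: zero}]
Let $\cL$ be given by Lemma~\ref{lem: infinite order}. Give $S_\cL$ a complete hyperbolic metric of finite area, with universal cover $\mathbb{H}$. We identify $G=\pi_1(Y\setminus\cL)$ with the group of all lifts to $\mathbb{H}$ of the iterates of $f$. These lifts extend to the circle at infinity, and the extensions do not change under isotopies of $f$. If $\widetilde x\in\mathbb{H}$ lies over a periodic point, then its stabilizer in $G$ is infinite cyclic and is generated by the class of the corresponding periodic orbit.

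\smallskip
\noindent\emph{Step 1: the torus and the sector.}
Take a standard form of $f|_{S_\cL}$, and choose one of its annuli in which a power of it twists nontrivially. The suspension of a boundary curve of this annulus is an embedded incompressible torus $T\subset Y\setminus\cL$.

Let $c\in G$ be a deck transformation representing this curve, and $G_c$ the subgroup of $G$ that fixes both endpoints of the axis of $c$. Let $s\ge1$ be the least integer such that $f^s$ preserves the oriented isotopy class of the curve. Then
\[G_c=\pi_1(T)\cong\Z^2\]
is generated by $c$ and a lift $t$ of $f^s$. If some element of $G$ exchanges the two endpoints, let $\iota$ be the automorphism of $G_c$ given by conjugation with it. It does not depend on the element and it inverts $c$, so its fixed vectors lie on one line. If there is no such element, let $\iota=\mathrm{Id}$.

The endpoints divide the circle at infinity into two open arcs. Let $\rho^-$ and $\rho^+$ be the translation numbers of $t$ on these arcs, normalized so that $c$ has translation number $1$ on both. We have $\rho^-\ne\rho^+$. Indeed, a power of the standard form is isotopic to a product of Dehn twists, with an exponent $e\ne0$ in our annulus. This product has lifts $t^-,t^+\in G_c$ that are the identity on the lifted pieces adjacent to the two sides of the lifted annulus, and $t^+=t^-c^{\pm e}$. The pieces have negative Euler characteristic, so $t^\pm$ has a fixed point in the corresponding open arc. Thus the two translation numbers of $t^+$ are $0$ and $\pm e$, which would be impossible if $\rho^-=\rho^+$.

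Choose a sector $\cS$ such that, for all nontrivial $h=c^pt^q\in\cS$, we have $q>0$ and the numbers $p+q\rho^-$ and $p+q\rho^+$ have opposite signs. If $\iota\ne\mathrm{Id}$, we also require that $\iota$ fixes no nonzero vector of $\cS$.

Fix a primitive $h=c^pt^q\in\cS$. For $n\ge1$, the only fixed points of $h^n$ at infinity are the endpoints of the axis. An element commuting with $h^n$ preserves this pair, and it cannot exchange the two points, by the choice of $\cS$. Hence
\begin{equation}\label{eq: centralizer}
\text{the centralizer of $h^n$ in $G$ is $G_c$, for every } n\ge1.
\end{equation}
In particular, $h$ is not a proper power in $G$.

\smallskip
\noindent\emph{Step 2: an orbit in the class $h$.}
Remove the two endpoints from the closed disc $\overline{\mathbb{H}}$ and take the quotient by $c$. We get a closed annulus, on which $h$ induces a homeomorphism $u$ isotopic to the identity. The interior of the annulus covers $S_\cL$, and $u^*\lambda-\lambda$ is exact there by \eqref{eq: exact}.

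Suppose that an essential simple closed curve is disjoint from its image under $u$. We may take it smooth and contained in the interior. The two curves then bound an annulus of positive $d\lambda$-area, which contradicts Stokes' theorem. So Theorem~\ref{thm: PB} applies, and $h$ has a fixed point $\widetilde x\in\mathbb{H}$.

Let $x\in S_\cL$ be its projection and $K$ the orbit of $x$. Since $h$ is not a proper power, it generates the stabilizer of $\widetilde x$. Thus $K$ represents $h$ and meets $S$ in $sq$ points. Its period is at most $sq\max\tau\le C|h|$.

\smallskip
\noindent\emph{Step 3: the knot type of $K$.}
Let $O=K\cap S$, and let $\psi$ be a standard form of $f$ on $S_{\cL\cup K}$. We fill in the points of $O$, so that $\psi$ is a homeomorphism of $S_\cL$ isotopic to $f$ relative to $O$. The isotopy identifies $Y\setminus\cL$ with the mapping torus of $\psi$, and $K$ with the suspension of $O$. We now let $G$ act on $\mathbb{H}$ by the lifts of the iterates of $\psi$. The element $h$ still fixes $\widetilde x$.

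No boundary curve of an annulus of $\psi$ bounds a disc in $S_\cL$. Otherwise, take a maximal such disc. It contains at least two points of $O$, and its images under $\psi$ are pairwise disjoint or equal. Its suspension is then a solid torus in which $K$ winds at least twice. This would make $h$ a proper power.

Let $P\subset S_\cL$ be the piece of $\psi$ containing $x$, and $\widetilde P$ its lift containing $\widetilde x$. By the previous paragraph, $\pi_1(P)$ is nontrivial and injects into $\pi_1(S_\cL)$. Since $\psi$ has finite order on the pieces, some power $h^n$, $n\ge1$, is the identity on $\widetilde P$. If $g\in G$ preserves $\widetilde P$, then $gh^ng^{-1}$ and $h^n$ are lifts of the same iterate of $\psi$ that agree on $\widetilde P$, so they are equal. By \eqref{eq: centralizer}, the stabilizer of $\widetilde P$ is contained in $G_c$.

It follows that $\pi_1(P)\subset\langle c\rangle$, so $P$ is an annulus. It also follows that the first return of $\psi$ to $P$ preserves the orientation of the core of $P$. This return map has finite order, so it is conjugate to a rotation, and $x$ lies on an invariant essential circle. The suspension of this circle is an embedded incompressible torus $T'\supset K$ with $\pi_1(T')\subset G_c$.

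By (T2), $T'$ is isotopic to $T$. So $K$ is isotopic to $k(h')$ for some $h'\in G_c$ that is conjugate to $h$ in $G$. The conjugating element carries the two fixed points of $h$ at infinity to the fixed points of $h'$, so it preserves the pair of endpoints. Therefore $h'=h$ or $h'=\iota h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: positive}]
Fix $r\ge2$. Since $r$ is arbitrary, it is enough to find $c>0$ with $\cK(L)\ge cL^r$ for large $L$. Take $\gamma$ and its template as in Lemma~\ref{lem: choice}, and a prime $d>r$ as in Lemma~\ref{lem: independent}. All the constants below may depend on these choices.

\smallskip
\noindent\emph{Step 1: a family of orbits.}
For a vector $m=(m_1,\dots,m_r)$ of positive integers, put $l_j=d(m_j+\dots+m_r)$. Let $K_m$ be the oriented curve on the template with itinerary
\[a^{l_1}b\,a^{l_2}b\cdots a^{l_{r-1}}b\,a^{l_r}b^{\,d-r+1}.\]
This word is primitive, because $l_1>\dots>l_r$. It contains $d$ letters $b$ and
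\[N(m)=d(m_1+2m_2+\dots+rm_r)\]
letters $a$. Write $\mathbf 1=(1,\dots,1)$.

The blocks $a^{l_j}$ correspond to $r$ disjoint spirals on the annulus of the template. They begin at points $x_1,\dots,x_r$ where $b$-strands land, and these points are numbered by increasing distance from $\gamma$. The radial order of the spirals is determined by the letters that follow the blocks, so it does not depend on $m$.

For $m=\mathbf 1$, choose disjoint circles $c_1,\dots,c_r$ on the annulus, parallel to $\gamma$, such that $c_j$ separates $\gamma$ and $x_1,\dots,x_j$ from the other landing points and from the exit to the strip $b$. Increasing $m_j$ by one adds $d$ turns to each of the first $j$ spirals. Up to an isotopy in $Y\setminus\gamma$, this amounts to applying $d$ Dehn twists along $c_j$. From now on we represent $K_m$ by the curve obtained from $K_{\mathbf 1}$ by these twists. Then all the $K_m$ lie in the exterior $E$ of a fixed thin neighbourhood of $\gamma$. Since the numbers of letters $a$ and $b$ are divisible by $d$,
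\begin{equation}\label{eq: null}
[K_m]=0\quad\text{in }H_1(E;\Z/d).
\end{equation}

\smallskip
\noindent\emph{Step 2: surgery along $\gamma$.}
Let $Y'$ be the result of surgery on $\gamma$ with the framing given by the annulus. Let $W$ be the corresponding cobordism from $Y$ to $Y'$. It has one two-handle and contains $E\times[0,1]$.

In $Y'$, the part of the annulus inside a circle slightly larger than $c_r$ extends to a disc. In this disc, $c_j$ surrounds exactly the points $x_1,\dots,x_j$. A thickening of the disc is a ball. The knot $K_m$ meets it in $r$ strands, which come from one side down to the points $x_j$ and then run in the disc to its boundary. A Dehn twist of the disc along $c_j$ can be undone by rotating the subdisc bounded by $c_j$. This puts one full twist into the first $j$ descending strands.

Hence $K_m$ is isotopic in $Y'$ to a knot $K'_m$ of the following form. In a fixed ball $D$, which $K_{\mathbf 1}$ crosses in $r$ parallel and coherently oriented strands, we insert $d(m_j-1)$ full twists into the first $j$ strands, for $j=2,\dots,r$. These twists commute, and they all have the same sign $\epsilon$.

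Given $m$ and $m'$, put $k_j=\epsilon d(m_j-m'_j)$. Using $j$ oriented band moves in $D$, we can split off $k_j$ full twists of the first $j$ strands as a torus link $T(j,jk_j)$. With $j-1$ further band moves this link becomes the knot $T(j,jk_j+1)$, which we cap with a cone. We obtain a connected oriented surface
\[F_{m,m'}\subset Y'\times[0,1]\]
from $K_m$ to $K_{m'}$ whose genus is bounded in terms of $r$. Its only singularities are cones over the knots $T(j,jk_j+1)$, $2\le j\le r$, up to a common mirror image.

\smallskip
\noindent\emph{Step 3: closed surfaces.}
By \eqref{eq: null}, we can choose a $\Z/d$-chain $C_m$ in $E$ with $\partial C_m=K_m$. In each oriented knot type that occurs in the family, choose one member $K_{m^*}$. For each $K_m$ of this type, fix an isotopy in $Y$ from $K_{m^*}$ to $K_m$, and let $I_m$ be its trace, regarded as a $2$-chain. In $Y'$, let $I'_m$ be a $2$-chain with boundary $K_m-K_{\mathbf 1}$, made of the trace of the isotopy from $K'_m$ to $K_m$ and of a chain in $D$. Define
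\begin{align*}
\alpha(m)&=[I_m-C_m+C_{m^*}]\in H_2(Y;\Z/d),\\
\beta(m)&=[I'_m-C_m+C_{\mathbf 1}]\in H_2(Y';\Z/d).
\end{align*}
Write $m\sim m'$ if $K_m$ and $K_{m'}$ have the same oriented knot type in $Y$, $\alpha(m)=\alpha(m')$, and $\beta(m)=\beta(m')$. The two homology groups are finite. So each knot type corresponds to a bounded number of equivalence classes.

\begin{claim}
There is $C>0$ such that, if $m\sim m'$ and $N(m),N(m')\ge C$, then $|m_j-m_j'|\le C$ for $2\le j\le r$, and $N(m)=N(m')$.
\end{claim}

Consider the closed oriented four-manifold
\[X=(Y\times[0,1])\cup W\cup(Y'\times[0,1])\cup(-W),\]
where the four pieces are glued cyclically. It does not depend on $m$ and $m'$. Let $\Sigma\subset X$ be the union of the following surfaces:
\begin{itemize}
\item in $Y\times[0,1]$, the annulus traced by the isotopy from $K_{m'}$ through $K_{m^*}$ to $K_m$;
\item in $W$, the annulus $K_m\times[0,1]$;
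\item in $Y'\times[0,1]$, the surface $F_{m,m'}$;
\item in $-W$, the annulus $K_{m'}\times[0,1]$.
\end{itemize}
It is closed, connected and oriented, and its genus is bounded.

Inserting the chains $C_m$ and $C_{m'}$ at the four interfaces, we write $\Sigma$ as a sum of four $\Z/d$-cycles. The cycles in $W$ and $-W$ bound $C_m\times[0,1]$ and $C_{m'}\times[0,1]$. The other two represent $\pm(\alpha(m)-\alpha(m'))$ and $\pm(\beta(m)-\beta(m'))$; for the second one we use $H_2(D)=0$. Therefore $[\Sigma]=0$ in $H_2(X;\Z/d)$.

By Lemma~\ref{lem: rokhlin} and \eqref{eq: torus signature}, the quantities
\[2\theta(1-\theta)\,\Sigma\cdot\Sigma\pm\sum_{j=2}^rk_jg_j(\theta),\qquad\theta\in\Big\{\frac1d,\dots,\frac{d-1}d\Big\},\]
are bounded independently of $m$ and $m'$. Here the sign does not depend on $\theta$. By Lemma~\ref{lem: independent}, the numbers $k_2,\dots,k_r$ and $\Sigma\cdot\Sigma$ are bounded. This proves the first assertion of the claim.

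In case (a) of Lemma~\ref{lem: choice}, we have
\[0=[K_m]-[K_{m'}]=(N(m)-N(m'))[\gamma]\quad\text{in }H_1(Y;\Q),\]
so $N(m)=N(m')$.

In case (b), we compute $\Sigma\cdot\Sigma$. Put $\nu=\nu(\gamma)\ne0$. The meridian of $\gamma$ vanishes in $H_1(Y';\Q)$, so the knots $K_m$ are rationally null-homologous in both $Y$ and $Y'$. Inserting rational chains at the interfaces, we write $[\Sigma]$ as a sum of four rational classes, one from each piece of $X$. These classes are mutually orthogonal, and the two that come from the product pieces have square zero.

The space $H_2(W;\Q)$ is spanned by $H_2(Y;\Q)$, which lies in the kernel of the intersection form, and by the class $\xi$ of the core of the handle capped with a rational chain. We have $\xi\cdot\xi=\pm\nu$. The class coming from $W$ has intersection number $\pm\lk(K_m,\gamma)$ with $\xi$, so its square is $\pm\lk(K_m,\gamma)^2/\nu$. The same computation applies to $K_{m'}$ in $-W$, with the opposite sign. Finally, $\lk(K_m,\gamma)=\nu N(m)+\eta$, where $\eta$ does not depend on $m$. Hence
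\[|\Sigma\cdot\Sigma|=|N(m)-N(m')|\cdot\big|\nu\big(N(m)+N(m')\big)+2\eta\big|.\]
The left side is bounded. So $N(m)=N(m')$ once these integers are large, and the claim is proved.

\smallskip
\noindent\emph{Step 4: counting.}
The numbers $N(m),m_2,\dots,m_r$ determine $m$. By the claim, for large $R$ every equivalence class has a bounded number of elements in $[R,2R]^r$. So the knots $K_m$ with $m\in[R,2R]^r$ have at least $cR^r$ different types, for some $c>0$. Each of them is isotopic to a periodic orbit of period at most a constant times $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The three cases exclude each other, since $\cK$ is bounded in cases i) and ii). Suppose that neither i) nor ii) holds. By \cite{CGH}, there are at least three periodic orbits. We orient $Y$ by $\lambda\wedge d\lambda$.

If the entropy is positive, iii) follows from Theorem~\ref{thm: positive}.

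If the entropy is zero, let $T$, $\cS$, $\iota$ and $C$ be given by Theorem~\ref{thm: zero}. Shrink $\cS$ so that both $\cS$ and $\iota\cS$ meet the lines of Lemma~\ref{lem: slopes} only at the origin. To each primitive $h\in\cS$ with $|h|\le L/C$ corresponds an orbit of period $\le L$ that is isotopic to $k(h)$ or to $k(\iota h)$. By Lemma~\ref{lem: slopes}, each knot type arises from a bounded number of classes $h$. By Section~\ref{sec: slopes}, there is $c>0$ such that the number of these classes is at least $cL^2$ for large $L$. This gives iii).
\end{proof}

\section{Self-intersections of closed geodesics on the sphere and the projective plane}

Before proving Theorem~\ref{thm: geodesics}, we recall the earlier results on this question.

Every Riemannian $\mathbb{S}^2$ has infinitely many closed geodesics, by Franks \cite{Franks} and Bangert \cite{Bangert}. Passing to the double cover, the same holds on $\R P^2$. These geodesics may all be simple. Indeed, Gromoll and Grove \cite{GrGr} proved that a metric on $\mathbb{S}^2$ all of whose geodesics are closed is Zoll. On $\R P^2$, such a metric has constant curvature \cite{Pries}.

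In the other direction, Angenent \cite{Angenent} showed that a simple closed geodesic whose Poincar\'e rotation number differs from that of a great circle has satellites of infinitely many flat knot types. His theorem gives no satellites in the resonant case, and the quadratic estimates of \cite{Albach,LWY} count geodesics rather than their types. Theorem~\ref{thm: geodesics} needs no condition on rotation numbers.

The proof consists in lifting the geodesics to the unit tangent bundle. There, curves with few self-intersections give only finitely many knots, and Theorem~\ref{thm: main} applies.

\begin{proof}[Proof of Theorem \ref{thm: geodesics}]
The geodesic flow is the Reeb flow of the Liouville form on the unit tangent bundle $Y$, which is a closed connected three-manifold. Its periodic orbits are the tangent lifts of the oriented prime closed geodesics, and their periods are the lengths. By the results just recalled, the flow has infinitely many periodic orbits and is not Besse. So Theorem~\ref{thm: main} gives $c>0$ with $\cK(L)\ge 2cL^2$ for large $L$.

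A deformation through immersed curves without self-tangencies lifts to an isotopy of knots in $Y$. Taking the two orientations into account, each flat knot type therefore gives at most two knot types in $Y$. This proves the estimate for flat knot types.

Now suppose that all prime closed geodesics have self-intersection number $\le n$. Their self-intersections are transverse. So a $C^1$-small perturbation turns each of them into an immersed curve with at most $n$ transverse double points and no triple points, without changing the knot type of its lift. Up to ambient isotopy, $\mathbb{S}^2$ and $\R P^2$ contain only finitely many such curves. Then $\cK(L)$ is bounded, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Albach}
Bernhard Albach.
\newblock Quadratic growth of geodesics on the two-sphere.
\newblock arXiv:2508.00147, 2025.

\bibitem{Angenent}
Sigurd~B. Angenent.
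\newblock Curve shortening and the topology of closed geodesics on surfaces.
\newblock {\em Ann. of Math. (2)}, 162:1187--1241, 2005.

\bibitem{Bangert}
Victor Bangert.
\newblock On the existence of closed geodesics on two-spheres.
\newblock {\em Internat. J. Math.}, 4:1--10, 1993.

\bibitem{BW1}
Joan~S. Birman and Robert~F. Williams.
\newblock Knotted periodic orbits in dynamical systems. I. Lorenz's equations.
\newblock {\em Topology}, 22:47--82, 1983.

\bibitem{BW2}
Joan~S. Birman and Robert~F. Williams.
\newblock Knotted periodic orbits in dynamical systems. II. Knot holders for fibered knots.
\newblock {\em Contemp. Math.}, 20:1--60, 1983.

\bibitem{Boyland}
Philip Boyland.
\newblock Topological methods in surface dynamics.
\newblock {\em Topology Appl.}, 58:223--298, 1994.

\bibitem{Carter}
Patricia~H. Carter.
\newblock An improvement of the Poincar\'e--Birkhoff fixed point theorem.
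\newblock {\em Trans. Amer. Math. Soc.}, 269:285--299, 1982.

\bibitem{CG}
Andrew~J. Casson and Cameron~McA. Gordon.
\newblock On slice knots in dimension three.
\newblock {\em Proc. Sympos. Pure Math.}, 32(2):39--53, 1978.

\bibitem{CDR}
Vincent Colin, Pierre Dehornoy, and Ana Rechtman.
\newblock On the existence of supporting broken book decompositions for contact forms in dimension 3.
\newblock {\em Invent. Math.}, 231:1489--1539, 2023.

\bibitem{CGHHL}
Dan Cristofaro-Gardiner, Umberto Hryniewicz, Michael Hutchings, and Hui Liu.
\newblock Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture.
\newblock arXiv:2310.07636, 2023.

\bibitem{CGH}
Dan Cristofaro-Gardiner and Michael Hutchings.
\newblock From one Reeb orbit to two.
\newblock {\em J. Differential Geom.}, 102:25--36, 2016.

\bibitem{Epstein}
David B.~A. Epstein.
\newblock Periodic flows on three-manifolds.
\newblock {\em Ann. of Math. (2)}, 95:66--82, 1972.

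\bibitem{BS}
{\em Every Reeb flow on a closed three-manifold has a Birkhoff section}.
\newblock Preprint, arXiv:2612.27157, 2026.

\bibitem{FM}
Benson Farb and Dan Margalit.
\newblock {\em A primer on mapping class groups}.
\newblock Princeton University Press, 2012.

\bibitem{Franks}
John Franks.
\newblock Geodesics on $S^2$ and periodic points of annulus homeomorphisms.
\newblock {\em Invent. Math.}, 108:403--418, 1992.

\bibitem{FH}
John Franks and Michael Handel.
\newblock Periodic points of Hamiltonian surface diffeomorphisms.
\newblock {\em Geom. Topol.}, 7:713--756, 2003.

\bibitem{FW}
John Franks and Robert~F. Williams.
\newblock Entropy and knots.
\newblock {\em Trans. Amer. Math. Soc.}, 291:241--253, 1985.

\bibitem{GG}
Jean-Marc Gambaudo and \'Etienne Ghys.
\newblock Signature asymptotique d'un champ de vecteurs en dimension 3.
\newblock {\em Duke Math. J.}, 106:41--79, 2001.

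\bibitem{GHS}
Robert~W. Ghrist, Philip~J. Holmes, and Michael~C. Sullivan.
\newblock {\em Knots and links in three-dimensional flows}.
\newblock Lecture Notes in Math. 1654, Springer, 1997.

\bibitem{GrGr}
Detlef Gromoll and Karsten Grove.
\newblock On metrics on $S^2$ all of whose geodesics are closed.
\newblock {\em Invent. Math.}, 65:175--177, 1981.

\bibitem{Guillou}
Lucien Guillou.
\newblock Th\'eor\`eme de translation plane de Brouwer et g\'en\'eralisations du th\'eor\`eme de Poincar\'e--Birkhoff.
\newblock {\em Topology}, 33:331--351, 1994.

\bibitem{HWZ}
Helmut Hofer, Krzysztof Wysocki, and Eduard Zehnder.
\newblock The dynamics on three-dimensional strictly convex energy surfaces.
\newblock {\em Ann. of Math. (2)}, 148:197--289, 1998.

\bibitem{HMS}
Umberto Hryniewicz, Al~Momin, and Pedro A.~S. Salom\~ao.
\newblock A Poincar\'e--Birkhoff theorem for tight Reeb flows on $S^3$.
\newblock {\em Invent. Math.}, 199:333--422, 2015.

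\bibitem{JS}
William~H. Jaco and Peter~B. Shalen.
\newblock Seifert fibered spaces in 3-manifolds.
\newblock {\em Mem. Amer. Math. Soc.}, 21(220), 1979.

\bibitem{Johannson}
Klaus Johannson.
\newblock {\em Homotopy equivalences of 3-manifolds with boundaries}.
\newblock Lecture Notes in Math. 761, Springer, 1979.

\bibitem{Katok}
Anatole Katok.
\newblock Lyapunov exponents, entropy and periodic orbits for diffeomorphisms.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 51:137--173, 1980.

\bibitem{Kuperberg}
Greg Kuperberg.
\newblock A volume-preserving counterexample to the Seifert conjecture.
\newblock {\em Comment. Math. Helv.}, 71:70--97, 1996.

\bibitem{LC05}
Patrice Le~Calvez.
\newblock Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 102:1--98, 2005.

\bibitem{LC06}
Patrice Le~Calvez.
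\newblock Periodic orbits of Hamiltonian homeomorphisms of surfaces.
\newblock {\em Duke Math. J.}, 133:125--184, 2006.

\bibitem{LC22}
Patrice Le~Calvez.
\newblock Conservative surface homeomorphisms with finitely many periodic points.
\newblock {\em J. Fixed Point Theory Appl.}, 24, 2022.

\bibitem{LS}
Yuri Lima and Omri Sarig.
\newblock Symbolic dynamics for three-dimensional flows with positive topological entropy.
\newblock {\em J. Eur. Math. Soc.}, 21:199--256, 2019.

\bibitem{Litherland}
Richard~A. Litherland.
\newblock Signatures of iterated torus knots.
\newblock In {\em Topology of low-dimensional manifolds}, Lecture Notes in Math. 722, pages 71--84. Springer, 1979.

\bibitem{LWY}
Hui Liu, Jian Wang, and Jingzhi Yan.
\newblock The growth of the number of periodic orbits for annulus homeomorphisms and non-contractible closed geodesics on Riemannian or Finsler $\mathbb{R}P^2$.
\newblock arXiv preprint, 2022.

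\bibitem{LM}
Jaume Llibre and Robert~S. MacKay.
\newblock A classification of braid types for diffeomorphisms of surfaces of genus zero with topological entropy zero.
\newblock {\em J. London Math. Soc. (2)}, 42:562--576, 1990.

\bibitem{Neumann}
Walter~D. Neumann.
\newblock Generalizations of the Poincar\'e Birkhoff fixed point theorem.
\newblock {\em Bull. Austral. Math. Soc.}, 17:375--389, 1977.

\bibitem{Pries}
Christian Pries.
\newblock Geodesics closed on the projective plane.
\newblock {\em Geom. Funct. Anal.}, 18:1774--1785, 2009.

\bibitem{Rokhlin}
Vladimir~A. Rokhlin.
\newblock Two-dimensional submanifolds of four-dimensional manifolds.
\newblock {\em Funct. Anal. Appl.}, 5:39--48, 1971.

\bibitem{Viro}
Oleg~Ya. Viro.
\newblock Branched coverings of manifolds with boundary and link invariants. I.
\newblock {\em Math. USSR-Izv.}, 7:1239--1256, 1973.

\bibitem{Waldhausen}
Friedhelm Waldhausen.
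\newblock On irreducible 3-manifolds which are sufficiently large.
\newblock {\em Ann. of Math. (2)}, 87:56--88, 1968.

\end{thebibliography}

\end{document}
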